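\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\ch{{\bf H}_{\mathbb C}^{2}}
\def\H{{\bf H}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\herm#1{\langle #1\rangle}

\newenvironment{proof}{\noindent{\sc Proof}:}{{\hfill \rule{1mm}{3mm}}\vspace{2mm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{co}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\title{On deformations of real Fuchsian groups into complex Fuchsian groups in the complex hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A Fuchsian group can act on the complex hyperbolic plane preserving either a totally real plane or a complex geodesic. For the modular group, Falbel--Koseleff and Gusevskii--Parker joined an action of the first kind to one of the second kind through discrete, faithful, type-preserving representations. The corresponding question for the $(p,q,\infty)$ triangle groups generated by real reflections, with $\max(p,q)>4$, was recorded as open by Schwartz in 2002. We answer it affirmatively for all $p$ and $q$, and in fact for every non-uniform lattice in the isometry group of the hyperbolic plane. For the Hecke groups we describe the whole component of the moduli space which contains the real Fuchsian group. No fundamental domain is constructed: the groups are obtained from a moving frame with prescribed Gram matrix.
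\end{abstract}

\quad {\sl MSC:} 20H10; 22E40; 32Q45; 53C43; 57S30

\quad {\sl Keywords:} Complex hyperbolic plane; Triangle group; Real reflection; Toda system.

\section*{Introduction}

A basic question about a discrete group of isometries of the complex hyperbolic plane $\ch$ is how far it can be deformed without losing discreteness. The natural groups to start from are the Fuchsian ones, and these come in two kinds. An {\sl $\R$-Fuchsian} group preserves a totally real geodesic plane, and a {\sl $\C$-Fuchsian} group preserves a complex geodesic. For a cocompact group the two kinds cannot be joined, since they have different Toledo invariants, and a deformation of a $\C$-Fuchsian group is again $\C$-Fuchsian, see Toledo \cite{T}. If the group has cusps, this obstruction disappears. One may then ask for a path from one kind to the other which consists of discrete and faithful representations and keeps the cusps parabolic.

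\vspace{2mm}

The simplest groups with a cusp are the triangle groups
$$\Gamma(p,q,\infty)=\langle r_0,r_1,r_2 \ :\ r_0^2=r_1^2=r_2^2=(r_0r_1)^p=(r_0r_2)^q=1\rangle,$$
where $2\le p\le q$, $q\geq 3$, and $r_1r_2$ is parabolic. We represent the generators by {\sl real reflections}, that is, by antiholomorphic involutions of $\ch$. Let us recall what is known in this setting.

Falbel and Koseleff \cite{FK} and Gusevskii and Parker \cite{GuP} found the required path for the modular group, the case $(p,q)=(2,3)$. Their proofs produce a fundamental domain for each value of the parameter. Falbel and Parker \cite{FP} then studied the whole moduli space of the modular group. These results pass to subgroups of finite index, and so apply to punctured surfaces of every topological type, but not to groups with torsion of higher order. For punctured surface groups, Will \cite{W} constructed another large family of discrete representations by bending the $\R$-Fuchsian ones.

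In his ICM address \cite[Section 4]{S}, Schwartz reports that Falbel and Koseleff claim their technique also for $\max(p,q)=4$, and he records the case of larger $p$ and $q$ as open. We have not found a later solution. This question should not be confused with the conjectures in \cite[Section 5]{S}, which concern groups generated by complex reflections and are not considered here.

\vspace{2mm}

Our first result answers the question. The rotation angle of a parabolic isometry is defined in Section 1.

\vspace{2mm}

\noindent {\bf Theorem A} \ {\sl For all $2\le p\le q$ with $q\geq3$, there is a continuous path $\rho_t$, $0\le t\le1$, of discrete, faithful, type-preserving, geometrically finite representations of $\Gamma(p,q,\infty)$ such that the three generators are sent to real reflections, $\rho_0$ is $\R$-Fuchsian, and $\rho_1$ is $\C$-Fuchsian. Up to sign, the rotation angle of $\rho_t(r_1r_2)$ is}
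$$3\pi t\Bigl(1-\frac1p-\frac1q\Bigr).$$

It is a special case of a theorem about all Fuchsian groups of finite covolume with cusps. Let $\H$ be the hyperbolic plane, let $\Gamma\subset{\rm Isom}(\H)$ be a non-uniform lattice, and let $\Gamma^+$ be its orientation-preserving subgroup. Torsion is allowed. Let $\mathcal A$ be the area of $\H/\Gamma^+$. For each of the $r$ cusps of $\H/\Gamma^+$ choose the generator $T_j$ of its stabilizer which is conjugate in ${\rm PSL}(2,\R)$ to $z\mapsto z+1$. We denote by $\Theta(\Gamma)$ the simplex of all $\theta\in\R^r$ such that
$$\theta_j\ge0,\qquad \theta_1+\dots+\theta_r\le \frac32\,\mathcal A,$$
and $\theta_j=\theta_k$ whenever $\Gamma$ interchanges the corresponding cusps.

\vspace{2mm}

\noindent {\bf Theorem B} \ {\sl There is a continuous family $\rho_\theta$, $\theta\in\Theta(\Gamma)$, of representations of $\Gamma$ in ${\rm Isom}(\ch)$ with the following properties.
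\begin{enumerate}
\item Every $\rho_\theta$ is discrete, faithful, type-preserving and geometrically finite.
\item The rotation angle of $\rho_\theta(T_j)$ is $\theta_j$ modulo $2\pi$.
\item The representation $\rho_0$ is $\R$-Fuchsian, and $\rho_\theta$ is $\C$-Fuchsian when $\sum\theta_j=\frac32\mathcal A$.
\item There is a $\rho_\theta$-equivariant fibration $\ch\to\H$ whose fibres are complex geodesics.
\end{enumerate}}

One consequence is that a punctured surface group has discrete, faithful, type-preserving representations with arbitrarily prescribed rotation angles at its cusps, see Corollary 3.1.

For the Hecke group $\Gamma(2,q,\infty)^+\cong\mathbb Z_2*\mathbb Z_q$, the family of Theorem B and its complex conjugate fill a whole component of the moduli space. Let $\mathcal M_q$ be the space of ${\rm PU}(2,1)$-conjugacy classes of those representations of this group which send the cusp to a parabolic element, and each of the two generators of finite order to a conjugate of its $\R$-Fuchsian image.

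\vspace{2mm}

\noindent {\bf Theorem C} \ {\sl For every $q\ge3$, the space $\mathcal M_q$ is homeomorphic to the interval $|\theta|\le 3\pi(1/2-1/q)$. Its midpoint is $\R$-Fuchsian, its endpoints are $\C$-Fuchsian, and all its points are discrete and faithful.}

\vspace{2mm}

The representations arise as follows. We look for a frame of $\C^{2,1}$ which depends on a point of $\H$, has Gram matrix ${\rm diag}(1,-1,1)$, and moves in such a way that its first vector is polar to a family of disjoint complex geodesics. Such a frame exists when two functions on $\H/\Gamma$ satisfy the Toda system. The angles $\theta_j$ prescribe the decay of one of these functions at the cusps. The maximum principle then gives estimates which do not depend on $\Gamma$, and these estimates imply discreteness.

Several of the ingredients are known. The frame equations are those of a complex variation of Hodge structure of type $(1,1,1)$, see Simpson \cite{Si}. For closed surfaces in $\ch$ they were studied by Loftin and McIntosh \cite{LM}; see also Bronstein \cite{Bro} for discreteness results in that setting. Hypersurfaces foliated by complex geodesics were used to prove discreteness by Falbel and Zocca \cite{FZ} and in \cite{FK}, and fibrations by complex geodesics appear in the work of Anan'in, Grossi and Gusevskii \cite{AGG}. The idea of obtaining a geometric structure from a Higgs bundle through a family of fibres is used, for other Lie groups, by Collier, Tholozan and Toulisse \cite{CTT} and by Filip \cite{Fi}. What we add is the deformation of the weights at the cusps, together with its continuity up to the face of the simplex where the equations degenerate and the group becomes $\C$-Fuchsian.

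Section 1 fixes the notation and gives a criterion for discreteness. In Section 2, we solve the Toda system and construct the frame. Section 3.1 contains the fibration by complex geodesics. Theorems A and B are proved in Section 3.2, and Theorem C in Section 3.3.

\section{The complex hyperbolic plane and its isometries}

We write $\C^{2,1}$ for $\C^3$ with the Hermitian product
$$\herm{Z,W}=z_1\bar w_1-z_2\bar w_2+z_3\bar w_3,$$
whose matrix is $J={\rm diag}(1,-1,1)$. The points of $\ch$ are the lines $[Y]$ with $\herm{Y,Y}<0$. The metric is
\begin{equation}\label{metric}
g=\frac{4\,\herm{dY^\perp,dY^\perp}}{-\herm{Y,Y}},
\end{equation}
where $dY^\perp$ is the component of $dY$ orthogonal to $Y$. A positive vector $N$ determines the complex geodesic $\{[Y]:\herm{Y,N}=0\}$, which has curvature $-1$. Holomorphic isometries are induced by unitary maps, and antiholomorphic ones by antiunitary maps. An antiunitary involution induces a {\sl real reflection}. Its fixed set is a totally real geodesic plane, which has curvature $-1/4$. For these facts see Goldman \cite{Go}.

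A holomorphic isometry is elliptic if its orbits are bounded, loxodromic if the distance from a point to its $n$-th image grows linearly in $n$, and parabolic otherwise. A lift of a parabolic isometry to ${\rm SU}(2,1)$ has eigenvalues
$$e^{-i\varphi},\qquad e^{-i\varphi},\qquad e^{2i\varphi}.$$
The number $3\varphi\in\R/2\pi\mathbb Z$ does not depend on the lift. We call it the {\sl rotation angle}.

\vspace{2mm}

We take $\H$ to be the upper half-plane with coordinate $z=x+iy$, metric $\sigma=|dz|^2/y^2$, area form $dA$ and Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$. A {\sl representation} of a lattice $\Gamma\subset{\rm Isom}(\H)$ will always send $\Gamma^+$ to holomorphic isometries and $\Gamma\setminus\Gamma^+$ to antiholomorphic ones. It is {\sl type-preserving} if it sends the elliptic, parabolic and hyperbolic elements of $\Gamma^+$ to elliptic, parabolic and loxodromic isometries respectively. It is {\sl $\R$-Fuchsian} if there is an equivariant homothety from $\H$ onto a totally real geodesic plane, and {\sl $\C$-Fuchsian} if there is an equivariant isometry from $\H$ onto a complex geodesic.

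\begin{prop}\label{bilip}
Let $\rho$ be a representation of a lattice $\Gamma$. Suppose that there is a $\rho$-equivariant bi-Lipschitz embedding $f:\H\to\ch$. Then $\rho$ is discrete, faithful, type-preserving and geometrically finite.
\end{prop}
\begin{proof}
The distances $d(z,\gamma z)$ and $d(f(z),\rho(\gamma)f(z))$ are comparable, uniformly in $z$ and $\gamma$. This gives the first three properties. By the stability of quasi-geodesics, $f$ extends to an equivariant homeomorphism from $\partial\H$ onto the limit set of $\rho(\Gamma)$, and it takes conical limit points to conical limit points. Any other point of $\partial\H$ is fixed by a parabolic subgroup of $\Gamma$ which acts cocompactly on its complement. So the limit set consists of conical limit points and bounded parabolic fixed points. This is one of the equivalent definitions of geometric finiteness in Bowditch \cite{B}.
\end{proof}

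\section{The Toda system and the moving frame}

\subsection{Functions with weights at the cusps}

Throughout Section 2, $S=\H/\Gamma_0$ is an oriented hyperbolic surface of finite area $|S|$ with punctures $x_1,\dots,x_s$, where $s\ge1$, and $\overline S$ is its compactification. We fix $y_0\geq2$ and disjoint neighbourhoods of the punctures, each identified with $\{y\ge y_0\}/(z\sim z+1)$. We call them the cusps. In a cusp, $\zeta=e^{2\pi iz}$ is a holomorphic coordinate on $\overline S$, and $\log|\zeta|=-2\pi y$.

For $\kappa\in\R^s$ put $|\kappa|=\sum\kappa_j$. We say that a function $\phi$ on $S$ {\sl has weights} $\kappa$ if
$$\phi=-2\kappa_j\,y+O(\log y)\qquad\hbox{in the $j$-th cusp, for every $j$.}$$

Let $G(\cdot,\cdot)$ be the Green function of some smooth conformal metric on $\overline S$. Near the diagonal it differs from $\frac1{2\pi}\log|\zeta-\zeta'|$ by a bounded function, in any local coordinate. For a signed measure $\nu$ on $\overline S$ of total mass zero, the function $G\nu=\int G(\cdot,x')\,d\nu(x')$ has distributional Laplacian $\nu$. Here Laplacians are regarded as measures, so that they depend only on the conformal structure.

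\begin{prop}\label{green}
For a smooth bounded function $h$ on $S$ and $\kappa\in\R^s$, put $\nu=h\,dA+2\sum\kappa_j\delta_{x_j}$. The equation $\Delta\phi=h$ has a solution with weights $\kappa$ if and only if
$$\int_S h\,dA=-2|\kappa|.$$
In this case the solutions with weights $\kappa$ are the functions $G\nu+{\rm const}$.
\end{prop}
\begin{proof}
The mean of $-\log|\zeta-\zeta'|$ over the circle $|\zeta'|=e^{-2\pi y'}$ is $2\pi\min(y,y')$, and
$$\int_{y_0}^\infty\min(y,y')\,\frac{dy'}{y'^2}=1+\log\frac y{y_0}.$$
Hence the logarithmic potential of the restriction of $h\,dA$ to a cusp is $O(\log y)$. The logarithmic potential of $2\kappa_j\delta_{x_j}$ is $-2\kappa_jy$. So, if $\nu$ has total mass zero, $G\nu$ is a solution with weights $\kappa$.

Conversely, let $\phi$ be such a solution. In a cusp, the difference between $\phi$ and the local logarithmic potential of $\nu$ is harmonic and is $o(\log|\zeta|)$. It therefore extends harmonically over the puncture. Thus $\nu$ is the distributional Laplacian of $\phi$ on the closed surface $\overline S$. It follows that $\nu$ has total mass zero and that $\phi-G\nu$ is constant.
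\end{proof}

\subsection{The Toda system}

We consider the system
\begin{equation}\label{toda}
\Delta u=2e^u-e^v-2,\qquad \Delta v=2e^v-e^u-2
\end{equation}
on $S$, and the simplex of weights
$$K=\Bigl\{\kappa\in\R^s:\ \kappa_j\ge0,\ \ |\kappa|\le\tfrac32|S|\Bigr\}.$$
The set where $|\kappa|=\frac32|S|$ will be called the {\sl outer face} of $K$.

\begin{prop}\label{exist}
Suppose that $\kappa\in K$ is not on the outer face. Then (\ref{toda}) has a unique smooth solution such that $u$ has weights $0$ and $v$ has weights $\kappa$. This solution depends continuously on $\kappa$ in $C^\infty_{loc}(S)$, and it satisfies
\begin{equation}\label{bounds}
0\le u\le\log2,\qquad v\le\log 2,
\end{equation}
\begin{equation}\label{integrals}
\int_S e^v\,dA=2\int_S(e^u-1)\,dA=2|S|-\frac43|\kappa|.
\end{equation}
\end{prop}
\begin{proof}
We begin with uniqueness. Let $(u,v)$ and $(u',v')$ be two solutions, and put
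$$U=u-u',\qquad V=v-v',\qquad W=U^2+UV+V^2.$$
From (\ref{toda}) we obtain
$$\Delta W=2\bigl(|\nabla U|^2+\nabla U\cdot\nabla V+|\nabla V|^2\bigr)+3U(e^u-e^{u'})+3V(e^v-e^{v'}).$$
Each of the three terms is non-negative. In the cusps, $W=O(\log^2y)=o(\log|\zeta|)$, so $W$ extends to a subharmonic function on $\overline S$ and is constant. Then the last two terms vanish, and $U=V=0$.

\vspace{2mm}

For existence we fix $c<\frac32|S|$ and work uniformly in all $\kappa\in K$ with $|\kappa|\le c$. Since $2c/|S|<3$, we can choose $0<\varepsilon<1$ and a smooth function $h_0\geq0$ with compact support in $S$ such that
$$\int_Sh_0\,dA=1,\qquad 2c\,h_0\le3-2\varepsilon.$$
Put
$$\psi=\sum_j 2\kappa_j\,G(\delta_{x_j}-h_0\,dA)-C_0.$$
Then $\Delta\psi=-2|\kappa|h_0\ge-3+2\varepsilon$, and $\psi=-2\kappa_jy+O(1)$ in the $j$-th cusp, uniformly in $\kappa$. As the weights are non-negative, we can choose the constant $C_0$, independent of $\kappa$, so that $e^\psi\le\varepsilon$ on $S$. The pair $(0,\psi)$ is a subsolution of (\ref{toda}), because
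$$0\ge 2-e^\psi-2,\qquad \Delta\psi\ge 2e^\psi-1-2.$$
The constant pair $(\log2,\log2)$ is a solution, and it lies above $(0,\psi)$.

Let $S_R$ be the compact surface obtained by removing the sets $\{y>R\}$ from the cusps. Starting from $(u_0,v_0)=(0,\psi)$, solve successively the linear equations
$$(4-\Delta)u_{k+1}=4u_k-2e^{u_k}+e^{v_k}+2,\qquad (4-\Delta)v_{k+1}=4v_k-2e^{v_k}+e^{u_k}+2$$
on $S_R$ with boundary values $(0,\psi)$. The right-hand sides are non-decreasing in both variables as long as these do not exceed $\log2$. By the maximum principle, both sequences increase and stay below $\log 2$. By elliptic regularity, they converge to a solution $(u_R,v_R)$ of (\ref{toda}) on $S_R$ with boundary values $(0,\psi)$, and
$$0\le u_R\le\log2,\qquad \psi\le v_R\le\log2.$$

We need a better upper bound for $v_R$ in the cusps. We have $\Delta v_R\ge-4$, while $\Delta(-2\kappa_jy+4\log y)=-4$. So $v_R+2\kappa_jy-4\log y$ is subharmonic on the annulus $y_0\le y\le R$. On the two boundary circles it is bounded above by a constant $C_1$ independent of $R$ and $\kappa$. Therefore
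\begin{equation}\label{cusp}
\psi\le v_R\le-2\kappa_jy+4\log y+C_1
\end{equation}
on this annulus. By interior elliptic estimates, a subsequence converges in $C^\infty_{loc}(S)$ as $R\to\infty$. The limit $(u,v)$ solves (\ref{toda}) and satisfies (\ref{bounds}) and (\ref{cusp}). In particular, it has the required weights.

\vspace{2mm}

Suppose that $\kappa^n\to\kappa$, with $|\kappa^n|\le c$. The bounds (\ref{bounds}) and (\ref{cusp}) are uniform. So the corresponding solutions form a precompact sequence in $C^\infty_{loc}(S)$, and every limit is a solution with weights $0$ and $\kappa$. Uniqueness gives continuity. Finally, $\Delta u$ and $\Delta v$ are bounded, and Proposition \ref{green} yields
$$\int_S(2e^u-e^v)\,dA=2|S|,\qquad\int_S(2e^v-e^u)\,dA=2|S|-2|\kappa|.$$
These two equations are equivalent to (\ref{integrals}).
\end{proof}

\noindent{\bf Remark} The existence of solutions is in the range of Simpson's theory of tame harmonic bundles \cite{Si}. We gave a direct proof because we need the bounds (\ref{bounds}) and the dependence on $\kappa$.

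\vspace{2mm}

By (\ref{integrals}), the function $e^v$ disappears as $\kappa$ approaches the outer face. In order to pass to the limit we write $e^v=\lambda^2e^w$ with a constant $\lambda\geq0$. The system becomes
\begin{equation}\label{toda2}
\Delta u=2e^u-\lambda^2e^w-2,\qquad \Delta w=2\lambda^2e^w-e^u-2.
\end{equation}

\begin{prop}\label{closed}
To every $\kappa\in K$ one can assign a solution $(u,w,\lambda)$ of (\ref{toda2}) with the following properties.
\begin{enumerate}
\item We have $0\le u\le\log2$ and $\lambda^2e^w\le2$, and $w$ has weights $\kappa$.
\item The assignment is continuous from $K$ to $C^1_{loc}(S)\times C^1_{loc}(S)\times\R$.
\item For $\kappa=0$, we have $e^u=\lambda^2e^w=2$. On the outer face, $u=0$ and $\lambda=0$.
\item The functions $u$ and $w$ are invariant under every isometry of $S$ which preserves the weights of the cusps.
\end{enumerate}
\end{prop}
\begin{proof}
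Off the outer face, let $(u,v)$ be given by Proposition \ref{exist} and put $h=\Delta v$. On the outer face, put $u=0$ and $h=-3$. In both cases $\int_S h\,dA=-2|\kappa|$, and we define
$$w=G\Bigl(h\,dA+2\sum\kappa_j\delta_{x_j}\Bigr).$$
Off the outer face, $v-w$ is constant by Proposition \ref{green}, and we put $\lambda=e^{(v-w)/2}$. On the outer face we put $\lambda=0$. Then (\ref{toda2}) and (1) hold. Property (3) holds because $u=v=\log2$ is the solution for $\kappa=0$.

To prove (2), let $\kappa^n\to\kappa$. We claim that
$$u_n\to u,\qquad \lambda_n^2e^{w_n}\to\lambda^2e^w\qquad\hbox{in }L^1(S).$$
If $\kappa$ is not on the outer face, this follows from Proposition \ref{exist} and dominated convergence. If it is on the outer face, the claim follows from (\ref{integrals}), since $u_n\geq0$. Consequently $h_n\to h$ in $L^1(S)$, and also in $L^2(S)$, because these functions are uniformly bounded. The functions $G(x,\cdot)$ are bounded in $L^2(S)$ when $x$ lies in a compact subset of $S$. Hence $w_n\to w$ locally uniformly. The Laplacians of $u_n$ and $w_n$ are uniformly bounded, so interior estimates give $u_n\to u$ and $w_n\to w$ in $C^1_{loc}(S)$. Integrating $\lambda_n^2e^{w_n}$ over a fixed disc now shows that $\lambda_n\to\lambda$.

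Off the outer face, (4) follows from uniqueness in Proposition \ref{exist}. On the outer face it follows by continuity along the segment from $0$ to $\kappa$.
\end{proof}

\subsection{The frame and its monodromy}

We lift $u$ and $w$ to $\H$. For a real function $\phi$, let $D\phi$ be the imaginary $1$-form $\frac12(\bar\partial-\partial)\phi$. Put $\eta=dz/y$ and $\varpi=-i\,dx/y$. Then
\begin{equation}\label{structure}
d\eta=\varpi\wedge\eta,\qquad d\varpi=\tfrac12\,\eta\wedge\bar\eta,\qquad dD\phi=\tfrac14\,\Delta\phi\ \eta\wedge\bar\eta,
\end{equation}
and $\varpi$ is the only imaginary $1$-form which satisfies the first of these equations. Define
$$\alpha=\tfrac12e^{u/2}\eta,\qquad\beta=\tfrac12\lambda e^{w/2}\eta,$$
$$\omega_1=\tfrac13D(2u+w)+\varpi,\qquad\omega_2=\tfrac13D(w-u),\qquad\omega_3=-\tfrac13D(u+2w)-\varpi.$$

\begin{prop}\label{frame}
There is a unique map $F=(N,P,M):\H\to{\rm SU}(2,1)$, where $N,P,M$ are the columns of $F$, such that $F(i)$ is the identity and
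\begin{equation}\label{ode}
\begin{aligned}
dN&=\omega_1N+\alpha P,\\
dP&=\bar\alpha N+\omega_2P+\beta M,\\
dM&=\bar\beta P+\omega_3M.
\end{aligned}
\end{equation}
In particular, the Gram matrix of $N,P,M$ is $J$ at every point. The map $F$ depends continuously on $\kappa\in K$, uniformly on compact subsets of $\H$.
\end{prop}
\begin{proof}
Equations (\ref{ode}) say that $dF=F\Omega$, where
$$\Omega=\begin{bmatrix}\omega_1&\bar\alpha&0\\ \alpha&\omega_2&\bar\beta\\ 0&\beta&\omega_3\end{bmatrix}.$$
The matrix $\Omega$ is traceless and $J\Omega$ is skew-Hermitian, so $\Omega$ takes values in the Lie algebra of ${\rm SU}(2,1)$. The integrability condition $d\Omega+\Omega\wedge\Omega=0$ consists of the equations
$$\alpha\wedge\beta=0,\qquad d\alpha=(\omega_1-\omega_2)\wedge\alpha,\qquad d\beta=(\omega_2-\omega_3)\wedge\beta,$$
$$d\omega_1=\alpha\wedge\bar\alpha,\qquad d\omega_3=-\beta\wedge\bar\beta.$$
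The first is clear. The next two follow from (\ref{structure}), since $\omega_1-\omega_2=Du+\varpi$ and $\omega_2-\omega_3=Dw+\varpi$. By (\ref{structure}), the last two are equivalent to
$$\tfrac13\Delta(2u+w)+2=e^u,\qquad\tfrac13\Delta(u+2w)+2=\lambda^2e^w,$$
and these follow from (\ref{toda2}). As $\H$ is simply connected, $F$ exists and is unique. By Proposition \ref{closed}, $\Omega$ depends continuously on $\kappa$, uniformly on compact sets. Hence so does $F$.
\end{proof}

For an isometry $\gamma$ of $\H$, define the function $\chi_\gamma$, of modulus one, by $\gamma^*\eta=\chi_\gamma\eta$ if $\gamma$ preserves orientation, and by $\gamma^*\eta=\chi_\gamma\bar\eta$ otherwise.

\begin{prop}\label{mono}
Let $\Gamma$ be a group of isometries of $\H$ which preserves $u$ and $w$. For every $\gamma\in\Gamma$ there is a unique map $\rho(\gamma)$ of $\C^{2,1}$, which lies in ${\rm SU}(2,1)$ if $\gamma$ preserves orientation and is antiunitary otherwise, such that
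\begin{equation}\label{equiv}
N(\gamma z)=\chi_\gamma(z)\,\rho(\gamma)N(z),\quad P(\gamma z)=\rho(\gamma)P(z),\quad M(\gamma z)=\overline{\chi_\gamma(z)}\,\rho(\gamma)M(z).
\end{equation}
The map $\rho$ is a homomorphism.
\end{prop}
\begin{proof}
The characterization of $\varpi$ after (\ref{structure}) gives
$$\gamma^*\varpi=\pm\varpi+d\chi_\gamma/\chi_\gamma.$$
We also have $\gamma^*D\phi=\pm D(\phi\circ\gamma)$. In both formulae the sign is $+$ if and only if $\gamma$ preserves orientation. Substituting into (\ref{ode}), we find that
\begin{equation}\label{change}
\bigl(\bar\chi_\gamma\cdot N\circ\gamma,\ \ P\circ\gamma,\ \ \chi_\gamma\cdot M\circ\gamma\bigr)
\end{equation}
solves (\ref{ode}) when $\gamma$ preserves orientation, and that its complex conjugate solves (\ref{ode}) otherwise. The frame (\ref{change}) takes values in ${\rm SU}(2,1)$, and two such solutions differ by left multiplication by a constant element of this group. This proves (\ref{equiv}). By the chain rule, $\chi_{\gamma\gamma'}=(\chi_\gamma\circ\gamma')\,\chi_{\gamma'}^{\pm1}$, with the sign determined by $\gamma$ as above. So $\rho(\gamma)\rho(\gamma')$ satisfies the equations which define $\rho(\gamma\gamma')$.
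\end{proof}

\noindent{\bf Remark} If $\gamma$ preserves orientation but not $u$ and $w$, the same computation shows that (\ref{change}) solves the system built from $u\circ\gamma$ and $w\circ\gamma$. Thus a change of the upper half-plane coordinate only conjugates $\rho$.

\vspace{2mm}

We can now compute the eigenvalues of the elliptic and parabolic elements.

\begin{prop}\label{eigen}
Let $\Gamma$ and $\rho$ be as in Proposition \ref{mono}.
\begin{enumerate}
\item If $\gamma\in\Gamma$ is the rotation through an angle $\varphi$ about $z$, then $N(z),P(z),M(z)$ are eigenvectors of $\rho(\gamma)$ with eigenvalues $e^{-i\varphi},1,e^{i\varphi}$.
\item If $T\in\Gamma$ is given by $z\mapsto z+c$ in the coordinate of the $j$-th cusp of $S$, then the eigenvalues of $\rho(T)$ are $e^{-ic\kappa_j/3}$, $e^{-ic\kappa_j/3}$, $e^{2ic\kappa_j/3}$.
\end{enumerate}
\end{prop}
\begin{proof}
In (1) we have $\chi_\gamma(z)=e^{i\varphi}$, and the assertion follows from (\ref{equiv}).

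In (2) we use the coordinate of the cusp, as the remark allows. Then $\chi_T=1$, so $F(z+c)=\rho(T)F(z)$. Hence $\rho(T)$ is conjugate to $F(iy)^{-1}F(iy+c)$ for every $y$. This matrix is obtained by integrating $dF=F\Omega$ along a horizontal segment of Euclidean length $c$ at height $y$.

The functions $u$ and $w+2\kappa_jy$ are $O(\log y)$, and their Euclidean Laplacians are $O(y^{-2})$. The interior gradient estimate on Euclidean discs of radius $y/2$ shows that their Euclidean gradients are $O(y^{-1}\log y)$. Now $D\phi(\partial_x)=\frac i2\phi_y$, and the forms $\alpha$, $\beta$, $\varpi$ are $O(1/y)$ on $\partial_x$. Therefore, uniformly in $x$,
$$\Omega(\partial_x)\longrightarrow\frac{i\kappa_j}3\,{\rm diag}(-1,-1,2)\qquad\hbox{as }y\to\infty.$$
So $F(iy)^{-1}F(iy+c)$ converges to the exponential of $c$ times this matrix. Its characteristic polynomial does not depend on $y$, and (2) follows.
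\end{proof}

\section{Paths of discrete groups and the moduli space of the Hecke groups}

\subsection{The fibration by complex geodesics}

Fix $\kappa\in K$ and let $F=(N,P,M)$ be the frame of Proposition \ref{frame}. The complex geodesic polar to $N(z)$ consists of the points $[P(z)+\xi M(z)]$ with $\xi$ in the unit disc $\mathbb D$. Define
$$\Phi:\H\times\mathbb D\longrightarrow\ch,\qquad\Phi(z,\xi)=[P(z)+\xi M(z)],$$
and put $f(z)=\Phi(z,0)$. The next proposition is the source of discreteness.

\begin{prop}\label{fibration}
The map $\Phi$ is a diffeomorphism, and for all $z,z'\in\H$
\begin{equation}\label{lip}
d(z,z')\le d\bigl(f(z),f(z')\bigr)\le2\,d(z,z').
\end{equation}
\end{prop}
\begin{proof}
Put $Y=P+\xi M$, so that $\herm{Y,Y}=-(1-|\xi|^2)$. The vectors $N$ and $M'=\bar\xi P+M$ form an orthogonal basis of $Y^\perp$, with $\herm{N,N}=1$ and $\herm{M',M'}=1-|\xi|^2$. By (\ref{ode}),
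$$dY=\bar\alpha N+(\omega_2+\xi\bar\beta)P+(d\xi+\beta+\xi\omega_3)M.$$
Taking the products with $N$ and $M'$ and using (\ref{metric}), we get
\begin{equation}\label{pull}
\Phi^*g=\frac{e^u\,\sigma}{1-|\xi|^2}+\frac{4\,\bigl|d\xi+\beta-\xi^2\bar\beta+\xi(\omega_3-\omega_2)\bigr|^2}{(1-|\xi|^2)^2}.
\end{equation}
This form is positive definite, so $\Phi$ is a local diffeomorphism. Since $u\ge0$, the projection to $(\H,\sigma)$ is $1$-Lipschitz for the metric $\Phi^*g$.

We show that $\Phi^*g$ is complete. Let $E$ be a bounded set for this metric. Its projection to $\H$ is bounded, and so is $\Phi(E)$. Hence the distance between $f(z)$ and $\Phi(z,\xi)$ is bounded for $(z,\xi)\in E$. This distance equals $2\,{\rm artanh}\,|\xi|$. So $|\xi|$ stays away from $1$ on $E$, and $E$ is relatively compact. Thus the metric is complete.

A local isometry from a complete manifold to a connected manifold is a covering map. As $\ch$ is simply connected, $\Phi$ is a diffeomorphism. The composition of $\Phi^{-1}$ with the projection to $\H$ is then a $1$-Lipschitz left inverse of $f$, which gives the first inequality in (\ref{lip}). Putting $\xi=0$ in (\ref{pull}), we obtain
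\begin{equation}\label{fmetric}
f^*g=(e^u+\lambda^2e^w)\,\sigma\le4\sigma,
\end{equation}
which gives the second.
\end{proof}

\begin{prop}\label{ends}
For $\kappa=0$, the map $f$ is a homothety onto a totally real geodesic plane. For $\kappa$ on the outer face, it is an isometry onto a complex geodesic.
\end{prop}
\begin{proof}
If $\kappa=0$, then $\alpha=\beta$, $\omega_2=0$ and $\omega_3=-\omega_1=\bar\omega_1$. It follows that the frame $(\overline M,\overline P,\overline N)$ also solves (\ref{ode}). So the antilinear map which fixes $P(z)$ and interchanges $N(z)$ and $M(z)$ does not depend on $z$. It is an antiunitary involution, and $f$ takes values in the fixed plane of the corresponding real reflection. By (\ref{fmetric}), $f^*g=4\sigma$.

If $\kappa$ is on the outer face, then $\beta=0$ and $dM=\omega_3M$. So the line spanned by $M$ is constant, and $f$ takes values in the complex geodesic polar to it. By (\ref{fmetric}), $f^*g=\sigma$.

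In both cases $f$ is a local homothety between complete simply connected surfaces, and hence a bijection.
\end{proof}

\subsection{From real Fuchsian to complex Fuchsian groups}

We return to an arbitrary non-uniform lattice $\Gamma$ and to the notation $\mathcal A$, $T_j$, $\Theta(\Gamma)$ of the Introduction. The following theorem contains Theorem B.

\begin{theorem}\label{main}
There is a continuous family of representations $\rho_\theta$, $\theta\in\Theta(\Gamma)$, which are discrete, faithful, type-preserving and geometrically finite. Each of them admits an equivariant fibration $\ch\to\H$ by complex geodesics, with an equivariant section satisfying (\ref{lip}). The rotation angle of $\rho_\theta(T_j)$ is $\theta_j$ modulo $2\pi$. The representation $\rho_0$ is $\R$-Fuchsian, and $\rho_\theta$ is $\C$-Fuchsian when $\sum\theta_j=\frac32\mathcal A$.
\end{theorem}
\begin{proof}
By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_0\subset\Gamma^+$ of finite index. Put $S=\H/\Gamma_0$ and $n=[\Gamma^+:\Gamma_0]$, so that $|S|=n\mathcal A$. By normality, all cusps of $S$ over the $j$-th cusp of $\H/\Gamma^+$ cover it with the same degree $k_j$, and there are $n/k_j$ of them. To each of these cusps we assign the weight $k_j\theta_j$. The resulting vector $\kappa$ satisfies
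$$|\kappa|=n\sum\theta_j.$$
So $\kappa\in K$, and $\kappa$ is on the outer face exactly when $\sum\theta_j=\frac32\mathcal A$. By the definition of $\Theta(\Gamma)$, the weights are invariant under $\Gamma/\Gamma_0$.

By Proposition \ref{closed}(4), the functions $u$ and $w$ are $\Gamma$-invariant. Let $\rho_\theta$ be the homomorphism given by Proposition \ref{mono}. It depends continuously on $\theta$, by Proposition \ref{frame} and (\ref{equiv}). Equations (\ref{equiv}) also show that the fibration of Proposition \ref{fibration} and its section $f$ are equivariant. By (\ref{lip}) and Proposition \ref{bilip}, $\rho_\theta$ is discrete, faithful, type-preserving and geometrically finite.

In the coordinate of a cusp of $S$ over the $j$-th cusp, a conjugate of $T_j$ acts as $z\mapsto z+1/k_j$. Proposition \ref{eigen}(2) therefore gives the eigenvalues
\begin{equation}\label{Tj}
e^{-i\theta_j/3},\qquad e^{-i\theta_j/3},\qquad e^{2i\theta_j/3}
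\end{equation}
for $\rho_\theta(T_j)$, so its rotation angle is $\theta_j$. The last assertion is Proposition \ref{ends}.
\end{proof}

\noindent{\sc Proof of Theorem A}: For $\Gamma=\Gamma(p,q,\infty)$, the orbifold $\H/\Gamma^+$ has one cusp, with $T_1$ conjugate to $(r_1r_2)^{\pm1}$, and its area is $\mathcal A=2\pi(1-1/p-1/q)$. Apply Theorem \ref{main} with $\theta=\frac32\mathcal A\,t$. Each generator $r_k$ is an orientation-reversing involution. By Proposition \ref{mono} its image is an antiunitary involution, and so it acts as a real reflection. {\hfill \rule{1mm}{3mm}}

\vspace{2mm}

\noindent{\bf Remark} For the modular group the rotation angle runs from $0$ to $\pi/2$. For large $p$ and $q$ it runs almost up to $3\pi$, so the parabolic element makes more than one full turn along the path. When $p\geq3$, we do not claim that the path contains all discrete representations of this kind.

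\begin{co}
Let $\Gamma$ be the fundamental group of an oriented hyperbolic surface of finite area with $r\geq1$ cusps, and let $\vartheta_1,\dots,\vartheta_r\in\R/2\pi\mathbb Z$ be arbitrary. Then $\Gamma$ has a discrete, faithful, type-preserving, geometrically finite representation in ${\rm PU}(2,1)$ for which the rotation angle of $T_j$ is $\vartheta_j$ for every $j$.
\end{co}
\begin{proof}
Let $\theta_j$ and $\theta_j'$ be the representatives of $\vartheta_j$ and $-\vartheta_j$ in $[0,2\pi)$. One of the sums $\sum\theta_j$, $\sum\theta_j'$ is at most $\pi r$. If the surface has genus $k$, then
$$\pi r\le3\pi(2k-2+r)=\tfrac32\mathcal A,$$
because either $k\geq1$ or $r\geq3$. So $\theta$ or $\theta'$ lies in $\Theta(\Gamma)$. In the first case take $\rho_\theta$, and in the second take the complex conjugate of $\rho_{\theta'}$.
\end{proof}

\subsection{The moduli space of the Hecke groups}

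Let $q\ge3$ and $\delta=\pi/q$. The Hecke group $\Gamma(2,q,\infty)^+$ is the free product of the cyclic groups generated by
$$a(z)=-\frac1z,\qquad b(z)=-\frac1{z+2\cos\delta}.$$
These are rotations through $\pi$ and $\pm2\delta$, and $T_1=ab$ is the translation $z\mapsto z+2\cos\delta$. The area is $\mathcal A=\pi(1-2/q)$.

Let $\rho$ represent a point of $\mathcal M_q$. By Proposition \ref{eigen}(1), applied to the $\R$-Fuchsian representation, $\rho(a)$ and $\rho(b)$ have lifts $A,B\in{\rm SU}(2,1)$ which fix a negative vector and whose other eigenvalues are $-1,-1$ and $e^{2i\delta},e^{-2i\delta}$ respectively. These lifts are unique. We put
$$\tau(\rho)={\rm tr}(AB).$$
This is a continuous function on $\mathcal M_q$.

\begin{prop}\label{trace}
The number $\tau(\rho)$ determines the conjugacy class of $\rho$. Moreover,
$$\tau(\rho)=2e^{-i\varphi}+e^{2i\varphi}\qquad\hbox{for some }\varphi\hbox{ with }|\varphi|\le\frac\pi2-\delta.$$
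\end{prop}
\begin{proof}
After a conjugation, $B={\rm diag}(e^{2i\delta},1,e^{-2i\delta})$ and
$$A(Z)=-Z-2\herm{Z,X}X,\qquad\herm{X,X}=-1.$$
A further conjugation by a diagonal unitary matrix makes the coordinates $X_1,X_2,X_3$ of $X$ non-negative. Since $X_2^2=1+X_1^2+X_3^2$, the numbers $X_1$ and $X_3$ determine the conjugacy class. We have
$$\tau=-{\rm tr}\,B-2\herm{BX,X}=1-2\cos2\delta+2(1-e^{2i\delta})X_1^2+2(1-e^{-2i\delta})X_3^2.$$
Put $m=\cos\delta-\cos3\delta=2\sin\delta\sin2\delta>0$. Multiplying by $e^{\pm i\delta}$ and taking real parts, we obtain
$$2mX_1^2={\rm Re}(e^{i\delta}\tau)+\cos3\delta,\qquad2mX_3^2={\rm Re}(e^{-i\delta}\tau)+\cos3\delta.$$
This proves the first assertion.

As $AB$ is parabolic, $\tau=2e^{-i\varphi}+e^{2i\varphi}$ for some $|\varphi|\le\pi$. The last two equations become
$$mX_1^2=\cos(\varphi-\delta)\bigl(1+\cos(\varphi+2\delta)\bigr),\qquad mX_3^2=\cos(\varphi+\delta)\bigl(1+\cos(\varphi-2\delta)\bigr).$$
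Suppose that $\pi/2-\delta<\varphi\le\pi$. Since $0<\delta\le\pi/3$, we then have $\cos(\varphi+\delta)<0$ and $|\varphi-2\delta|<\pi$. This gives $X_3^2<0$, which is impossible. In the same way, $-\pi\le\varphi<\delta-\pi/2$ gives $X_1^2<0$.
\end{proof}

We can now prove Theorem C in a more precise form.

\begin{theorem}
For every $\theta$ with $|\theta|\le3\pi(1/2-1/q)$, there is exactly one point of $\mathcal M_q$ with
$$\tau=2e^{-i\theta/3}+e^{2i\theta/3},$$
and this correspondence is a homeomorphism from the interval onto $\mathcal M_q$. All points of $\mathcal M_q$ are discrete, faithful and geometrically finite. The midpoint of the interval is $\R$-Fuchsian, and the endpoints are $\C$-Fuchsian.
\end{theorem}
\begin{proof}
We have $3\pi(1/2-1/q)=\frac32\mathcal A$. For $0\le\theta\le\frac32\mathcal A$, let $\rho_\theta$ be the representation of Theorem \ref{main}. By Proposition \ref{eigen}(1), it represents a point of $\mathcal M_q$, and the matrices given by Proposition \ref{mono} are the lifts $A$ and $B$. By (\ref{Tj}), its trace $\tau$ has the stated value. The complex conjugate of $\rho_\theta$ also represents a point of $\mathcal M_q$, and its trace corresponds to $-\theta$.

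By Proposition \ref{trace}, with $\varphi=\theta/3$, these representations exhaust $\mathcal M_q$, and the two definitions agree at $\theta=0$. We thus have a continuous map from the interval onto $\mathcal M_q$. Its composition with $\tau$ is injective and hence a homeomorphism onto its image. So the map itself is a homeomorphism. The remaining assertions follow from Theorem \ref{main}.
\end{proof}

\noindent{\bf Remark} The conjugacy class of an element of finite order cannot change under a continuous deformation. Hence $\mathcal M_q$ is a full connected component of the space of conjugacy classes of representations of the Hecke group for which $ab$ is parabolic. For $q=3$ we recover the family of \cite{FK} and \cite{GuP}.

\begin{thebibliography}{88888}

\bibitem{AGG} S. Anan'in, C.H. Grossi, N. Gusevskii, Complex hyperbolic structures on disc bundles over surfaces. Int. Math. Res. Not. (2011), no. 19, 4295--4375.

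\bibitem{B} B.H. Bowditch, Geometrical finiteness with variable negative curvature. Duke Math. J. 77 (1995), 229--274.

\bibitem{Bro} S. Bronstein, Almost-Fuchsian representations in ${\rm PU}(2,1)$. Preprint, 2024.

\bibitem{CTT} B. Collier, N. Tholozan, J. Toulisse, The geometry of maximal representations of surface groups into ${\rm SO}_0(2,n)$. Duke Math. J. 168 (2019), 2873--2949.

\bibitem{FK} E. Falbel, P.-V. Koseleff, A circle of modular groups in ${\rm PU}(2,1)$. Math. Res. Lett. 9 (2002), 379--391.

\bibitem{FP} E. Falbel, J.R. Parker, The moduli space of the modular group in complex hyperbolic geometry. Invent. Math. 152 (2003), 57--88.

\bibitem{FZ} E. Falbel, V. Zocca, A Poincar\'e's polyhedron theorem for complex hyperbolic geometry. J. Reine Angew. Math. 516 (1999), 133--158.

\bibitem{Fi} S. Filip, Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents. Preprint, 2021.

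\bibitem{Go} W.M. Goldman, Complex hyperbolic geometry. Oxford University Press, 1999.

\bibitem{GuP} N. Gusevskii, J.R. Parker, Complex hyperbolic quasi-Fuchsian groups and Toledo's invariant. Geom. Dedicata 97 (2003), 151--185.

\bibitem{LM} J. Loftin, I. McIntosh, Equivariant minimal surfaces in $\mathbb{CH}^2$ and their Higgs bundles. Asian J. Math. 23 (2019), 71--106.

\bibitem{S} R.E. Schwartz, Complex hyperbolic triangle groups. Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol. II, 339--349. arXiv:math/0304268.

\bibitem{Si} C.T. Simpson, Harmonic bundles on noncompact curves. J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{T} D. Toledo, Representations of surface groups in complex hyperbolic space. J. Differential Geom. 29 (1989), 125--133.

\bibitem{W} P. Will, Bending Fuchsian representations of fundamental groups of cusped surfaces in ${\rm PU}(2,1)$. J. Differential Geom. 90 (2012), 473--520.

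\end{thebibliography}
\end{document}
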